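\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{conj}[thm]{Conjecture}

\DeclareMathOperator{\spt}{spt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}

\title{Exceptional pins and universal sets for planar distances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A78, 28A80, 68Q30}

\begin{document}

\begin{abstract}
Let $Y\subseteq\R^2$ be an analytic set of Hausdorff dimension $b$, and let $\Delta_x(Y)$ be its set of distances from a pin $x$. We prove that
\[
\dim_H\{x\in\R^2:\dim_H(\Delta_x(Y))<u\}\le\max\{2u-b,0\}
\]
whenever $u\le\min\{2b/3,1\}$. This is sharp, and it covers every $u\le1$ when $b\ge3/2$. We also prove that $\dim_H(\Delta_x(Y))=\min\{b,1\}$ for all $x$ outside a set of dimension at most $1.629\min\{b,1\}$. Consequently, every planar set of Hausdorff dimension greater than $1.629$ is universal for pinned distances, with no regularity assumption.
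\end{abstract}

\maketitle

\section{Introduction}

For $Y\subseteq\R^2$ and $x\in\R^2$, write
\[
\Delta_x(Y)=\{|x-y|:y\in Y\}
\]
for the distance set of $Y$ pinned at $x$. Falconer's conjecture in the plane says that a compact set of dimension greater than one determines a set of distances of positive length. A proof was recently released by OpenAI \cite{OAI}; see \cite{ILLLR} for an exposition. The pinned version remains open, even at the level of dimension.

The quantitative form of the pinned problem goes back to Peres and Schlag \cite{PS}. It asks for the largest possible dimension of the set of \emph{exceptional pins}
\[
\E_u(Y)=\{x\in\R^2:\dim_H(\Delta_x(Y))<u\}.
\]
For orthogonal projections, the corresponding question was Oberlin's conjecture, which Ren and Wang proved \cite{RW}. It is natural to expect the same answer for distances.

\begin{conj}\label{conj}
If $Y\subseteq\R^2$ is analytic, $b=\dim_H(Y)$ and $0<u\le\min\{b,1\}$, then $\dim_H(\E_u(Y))\le\max\{2u-b,0\}$.
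\end{conj}

This contains the dimension version of the pinned Falconer conjecture, since it implies $\sup_{x\in Y}\dim_H(\Delta_x(Y))=\min\{b,1\}$.

Peres and Schlag proved that $\dim_H(\E_u(Y))\le 2+u-\max\{b,1\}$. For $b>1$ there have been many improvements \cite{KS,Liu,GIOW,Stull,FS23}. Most recently, Iosevich and Yavicoli \cite{IY} showed, among other estimates, that $\dim_H(\E_u(Y))\le1$ for $u\le0.7813$. For $b\le1$ and pins in $Y$, the bounds of Shmerkin and Wang \cite{SW} and of Fiedler and Stull \cite{FS} were improved to $\sup_{x\in Y}\dim_H(\Delta_x(Y))\ge3b/4$ in \cite{CCLLMS}. Our main theorem allows the pins and the target to have arbitrary dimensions. Let
\[
\kappa=\frac{10-3e}{24-7e}=0.3711\ldots
\]
be the constant of Katz and Tardos \cite{KT}.

\begin{thm}\label{thm:main}
Let $X,Y\subseteq\R^2$ be analytic sets of Hausdorff dimensions $a>0$ and $b>0$, and put $\theta=\min\{b,\frac{a+b}2,1\}$. Then
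\[
\sup_{x\in X}\dim_H(\Delta_x(Y))\ge\Psi(a,b):=\min\left\{\theta,\ \frac{a+(3-2\kappa)b+\kappa\theta}{5-2\kappa}\right\}.
\]
\end{thm}

\begin{cor}\label{cor:exc}
If $Y\subseteq\R^2$ is analytic, $b=\dim_H(Y)$ and $0<u\le\min\{b,1\}$, then
\[
\dim_H(\E_u(Y))\le\max\{0,\ 2u-b,\ (5-3\kappa)u-(3-2\kappa)b\}.
\]
In particular, Conjecture \ref{conj} holds whenever $u\le2b/3$, and it holds for all $u$ if $b\ge3/2$.
\end{cor}

The bound $2u-b$ cannot be lowered (Proposition \ref{prop:sharp}), so the exceptional set problem is solved in this range. The range matches the one in which Mathialagan \cite{Mat} obtained the sharp bound for $m$ pins and $n$ points from the crossing lemma, namely $m\le n^{1/3}$.

We do not prove Conjecture \ref{conj} for $u>2b/3$, and we do not settle the pinned Falconer conjecture. For $X=Y$ of dimension $d\le1$, Theorem \ref{thm:main} gives the lower bound $\frac{4-\kappa}{5-2\kappa}d>0.852\,d$.

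The proof uses effective dimension, in the framework of \cite{Stull,FS23,FS}, where two points at the same distance from a pin are compared through their perpendicular bisector. Its model in discrete geometry is the work of Sz\'ekely \cite{Sze} and of Solymosi and T\'oth \cite{ST}. The idea of applying the Katz--Tardos and Ren--Wang theorems together to bisectors appears in Iosevich and Yavicoli \cite{IY}. The translation of the Ren--Wang theorem into Kolmogorov complexity follows Cs\"ornyei and Stull \cite{CSrad,CShyp}.

The new ingredient is a way of combining all scales without loss. We pair the information in the pin at scale $\delta^{w}$ with the information in the target at scale $\delta^{1-w}$ that the distance fails to reveal. We bound the sum of the two, first where they overlap and then across the gaps between them. The only error comes from bisectors containing many pins, and in the sharp range it does not affect the final bound.

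\subsection{Universal sets for pinned distances}

Fiedler and Stull \cite{FS} call $X\subseteq\R^2$ \emph{universal for pinned distances} for a class of sets if each $Y$ in the class has a pin $x\in X$ with
\[
\dim_H(\Delta_x(Y))=\min\{\dim_H(Y),1\}.
\]
They proved that compact Ahlfors--David regular sets of dimension greater than one are universal for Borel sets. They also obtained a version with a supremum over $x$ when $\dim_H(X)=\dim_P(X)>1$. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} showed that pin sets of arbitrarily small dimension suffice if they carry a spread-out measure.

Each of these results assumes that $X$ behaves well at every scale. As far as we know, no condition of the form $\dim_H(X)>c$ with $c<2$ was known to be sufficient. For example, the Peres--Schlag bound equals $2$ when $u=b=1$. We show that size alone is enough.

\begin{thm}\label{thm:universal}
Every $X\subseteq\R^2$ with $\dim_H(X)>2-\kappa=1.6288\ldots$ is universal for pinned distances for the class of analytic sets. More generally, any $X\subseteq\R^2$ is universal for the class of analytic sets $Y$ with $(2-\kappa)\min\{\dim_H(Y),1\}<\dim_H(X)$.
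\end{thm}

\section{Preliminaries}

\subsection{Kolmogorov complexity and effective dimension}

We write $K^A(p\mid q)$ for the prefix-free complexity of a string $p$ given a string $q$, relative to an oracle $A$. Tuples of rationals are identified with strings. We use the symmetry of information and two counting facts \cite{LV}.
\begin{itemize}
\item Fewer than $2^{k+1}$ strings $p$ satisfy $K^A(p\mid q)\le k$.
\item If $p$ lies in a finite set $S$ that can be enumerated from $A$, $q$ and $k$ further bits, then $K^A(p\mid q)\le\log|S|+k$, up to logarithmic terms.
\end{itemize}
For $z\in\R^m$, let $K^A_r(z)$ be the complexity of the dyadic cube of side $2^{-r}$ containing $z$. The effective dimension of $z$ is
\[
\dim^A(z)=\liminf_{r\to\infty}\frac{K^A_r(z)}{r}.
\]
A superscript $A,x$ means that the point $x$ is also available as an oracle.

\subsection{The point-to-set principle}

We need the following two forms of the principle. The first is due to J.~Lutz and N.~Lutz \cite{LL}. The second comes from Hitchcock's theorem on effectively compact sets; see \cite{Stull} and \cite[Section 5]{FS}.

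\begin{thm}\label{thm:p2s}
\textup{(i)} For every oracle $A$, the set $\{z:\dim^A(z)\le t\}$ has Hausdorff dimension at most $t$.

\textup{(ii)} For every compact $Y\subseteq\R^2$ there is an oracle $A_Y$ such that, whenever $A$ computes $A_Y$, $x\in\R^2$ and $y\in Y$,
\[
\dim_H(\Delta_x(Y))\ge\dim^{A,x}(|x-y|).
\]
\end{thm}

\subsection{Limiting complexity}

We remove error terms by passing to a limit. Fix an oracle $A$, integers $r_n\to\infty$ and a nonprincipal ultrafilter on the indices $n$. Limits in $n$, and statements about large $n$, are taken along this ultrafilter. We write $\delta=2^{-r_n}$, usually suppress $n$, and ignore the rounding of $tr_n$ to an integer.

An \emph{object} is a sequence $U=(U_n)$ of strings of length $O(r_n)$. Define
\[
H(U\mid V)=\lim_n\frac{K^A(U_n\mid V_n)}{r_n},\qquad I(U;V\mid W)=H(U\mid W)-H(U\mid V,W).
\]
The symmetry of information becomes the exact chain rule
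\[
H(U,V\mid W)=H(U\mid W)+H(V\mid U,W).
\]
Hence $I$ is symmetric and nonnegative, and the usual rules for Shannon entropy apply. We say that $V$ \emph{determines} $U$ if $H(U\mid V)=0$. Two objects are \emph{equivalent} if each determines the other.

For a bounded sequence $z$ of points of $\R^m$ and $t\ge0$, let $z[t]$ be the lower left corner of the dyadic cube of side $\delta^t$ containing $z$. Moving $z$ by $\delta^{t-o(1)}$ replaces $z[t]$ with an equivalent object. In particular, we may use a fixed computable rounding when $z$ is computed from other objects. The function $t\mapsto H(z[t]\mid V)$ is nondecreasing and $m$-Lipschitz, and it vanishes at $0$.

An \emph{admissible map} is a sequence of total functions, computed by programs of length $O(\log r_n)$, that sends objects to objects. The following is the complexity version of taking a conditionally independent copy of a random variable. Its proof is the standard typization argument of \cite{HRSV}.

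\begin{lem}\label{lem:copy}
Let $U,V,Z$ be objects and let $F_0,F_1,F_2,\dots$ be admissible maps. There is an object $U'$ such that $F_0(U',V)=F_0(U,V)$,
\[
H(U'\mid V,Z)=H(U'\mid V)=H(U\mid V),
\]
and $H(F_j(U',V))=H(F_j(U,V))$ for every $j$.
\end{lem}

\begin{proof}
Let $S_n$ be the set of strings $p$, no longer than $U_n$, such that $F_0(p,V_n)=F_0(U_n,V_n)$ and, for all $j\le J_n$,
\begin{align*}
K^A(F_j(p,V_n))&\le K^A(F_j(U_n,V_n)),\\
K^A(p,V_n\mid F_j(p,V_n))&\le K^A(U_n,V_n\mid F_j(U_n,V_n)).
\end{align*}
If $J_n\to\infty$ slowly enough, then $S_n$ can be enumerated from $V_n$ and $o(r_n)$ bits. It contains $U_n$, so $\log|S_n|\ge K^A(U_n\mid V_n)-o(r_n)$. Choose $U'_n\in S_n$ with $K^A(U_n'\mid V_n,Z_n)\ge\log|S_n|-1$. Then $H(U'\mid V,Z)\ge H(U\mid V)$, and so $H(U',V)\ge H(U,V)$. On the other hand,
\[
H(U',V)=H(F_j(U',V))+H(U',V\mid F_j(U',V)),
\]
and each term on the right is at most the corresponding term for $U$. Thus equality holds throughout.
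\end{proof}

We call $U'$ a \emph{copy of $U$ over $V$, independent of $Z$}. In applications, the list $F_j$ contains all tuples of the quantities under discussion, at rational precisions and at the finitely many precisions already fixed. By the chain rule and continuity, all conditional complexities of these quantities are then the same for $(U',V)$ as for $(U,V)$.

\section{Projection theorems}

\subsection{Points and lines}

Identify the line $\{(t,ct+c'):t\in\R\}$ with the point $(c,c')$. For a dyadic number $\gamma$, a dyadic $\gamma$-tube is the union of the lines in a dyadic $\gamma$-square of parameters with $|c|\le1$. A family of dyadic $\gamma$-squares is a $(\gamma,t,C)$-set if every ball of radius $r\in[\gamma,1]$ meets at most a fraction $Cr^t$ of its members. The same definition applies to tubes through their parameters.

\begin{thm}[{Ren--Wang \cite[Theorem 4.1]{RW}}]\label{thm:RW}
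For $\sigma\in(0,1]$, $t\in(0,2]$ and $\ve>0$ there is $\eta>0$ such that the following holds for all small dyadic $\gamma$. Let $\mathcal P$ be a nonempty $(\gamma,t,\gamma^{-\eta})$-set of squares in $[0,1)^2$. For each $P\in\mathcal P$, let $\mathcal T(P)$ be a $(\gamma,\sigma,\gamma^{-\eta})$-set of $M$ dyadic tubes meeting $P$. Then
\[
\Big|\bigcup_{P\in\mathcal P}\mathcal T(P)\Big|\ge\gamma^{-\min\{t,\frac{t+\sigma}2,1\}+\ve}M.
\]
\end{thm}

\begin{prop}\label{prop:inc}
Let $L>0$ and $\sigma\in(0,1]$, and let $V$ be an object. Let $p$ and $\ell$ be bounded sequences of points and of lines, with $p$ within $\delta^{L-o(1)}$ of $\ell$. Suppose that
\[
H(\ell[\lambda]\mid p[L],V)\ge\sigma\lambda\qquad(0\le\lambda\le L).
\]
\begin{enumerate}
\item[(a)] If $t>0$ and $H(p[\lambda]\mid V)\ge t\lambda$ for all $\lambda\le L$, then
\[
I(p[L];\ell[L]\mid V)\ge\min\{t,\tfrac{t+\sigma}2,1\}L.
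\]
\item[(b)] If $\tau>0$ and $H(p[\lambda]\mid\ell[L],V)\ge\tau\lambda$ for all $\lambda\le L$, then
\[
I(p[L];\ell[L]\mid V)\ge\min\{\sigma+\tau,1\}L.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Replace $\ell$ with the parallel line through $p$. After a fixed rational affine map, we may assume that $p\in[0,1)^2$ and that $\ell$ has slope in $(-1,1)$. Neither step changes any quantity in the statement.

(a) Necessarily $t\le2$. Given $\ve$, take $\eta$ from Theorem \ref{thm:RW} and put $\gamma=\delta^L$. Fix a finite grid in $[0,L]$ that contains both endpoints and has mesh at most $\eta L/4$. Let $S$ be the set of pairs $(P,T)$, consisting of a dyadic $\gamma$-square in $[0,1)^2$ and a dyadic $\gamma$-tube meeting it, such that for every grid point $\lambda$
\begin{align*}
K^A(T\mid V)&\le K^A(\ell[L]\mid V),\\
K^A(P\mid P[\lambda],V)&\le K^A(p[L]\mid p[\lambda],V),\\
K^A(T\mid T[\lambda],P,V)&\le K^A(\ell[L]\mid\ell[\lambda],p[L],V).
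\end{align*}
This set contains $(p[L],\ell[L])$ and can be enumerated from $V$ and $O(\log r_n)$ bits. Write $S(P)$ for its section over $P$. Let $M$ be the largest power of two not exceeding $|S(p[L])|$, and let $\mathcal P=\{P:|S(P)|\ge M\}$. Then $\mathcal P$ is enumerable in the same sense and contains $p[L]$. Hence
\[
|\mathcal P|\ge\delta^{-H(p[L]\mid V)+o(1)},\qquad M\ge\delta^{-H(\ell[L]\mid p[L],V)+o(1)}.
\]
For $P\in\mathcal P$, choose a set $\mathcal T(P)\subseteq S(P)$ of $M$ tubes.

If $\lambda$ is a grid point, a dyadic $\delta^\lambda$-square contains at most
\[
\delta^{-H(p[L]\mid p[\lambda],V)-o(1)}\le\delta^{t\lambda-o(1)}|\mathcal P|
\]
members of $\mathcal P$. Likewise, a dyadic $\delta^\lambda$-square of parameters contains at most $\delta^{\sigma\lambda-o(1)}M$ members of $\mathcal T(P)$. Radii between grid points cost a further factor of at most $\gamma^{-\eta/2}$, so Theorem \ref{thm:RW} applies. There are at most $\delta^{-H(\ell[L]\mid V)-o(1)}$ tubes in total, and therefore
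\[
H(\ell[L]\mid V)\ge H(\ell[L]\mid p[L],V)+\big(\min\{t,\tfrac{t+\sigma}2,1\}-\ve\big)L.
\]
Let $\ve\to0$.

(b) Put $i=\inf_{0<\lambda\le L}I(p[\lambda];\ell[\lambda]\mid V)/\lambda$. Then $H(p[\lambda]\mid V)\ge(i+\tau)\lambda$ for all $\lambda\le L$. Applying (a) with each such $\lambda$ in place of $L$ gives
\[
i\ge\min\{i+\tau,\tfrac{i+\tau+\sigma}2,1\}.
\]
Since $\tau>0$, this forces $i\ge\min\{\sigma+\tau,1\}$.
\end{proof}

\subsection{Sums of angles}

If two points on a circle have angles $\varphi_1$ and $\varphi_2$, their bisector has angle $(\varphi_1+\varphi_2)/2$. We control such sums with the following theorem.

\begin{thm}[{Katz--Tardos \cite[Corollary 5]{KT}}]\label{thm:KT}
For every $0<\kappa'<\kappa$ there are $k\ge3$ and $c>0$ with the following property. If a real $N\times k$ matrix has pairwise distinct entries, then at least $cN^{\kappa'}$ numbers occur as the sum of two different entries from a common row.
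\end{thm}

\begin{lem}\label{lem:sums}
Let $\kappa'$ and $k$ be as above. For bounded real sequences $\varphi_1,\dots,\varphi_k$, any $\lambda\ge0$ and any object $V$,
\[
\max_{i<j}H\big((\varphi_i+\varphi_j)[\lambda]\mid V\big)\ge\kappa'\min_iH(\varphi_i[\lambda]\mid V).
\]
\end{lem}

\begin{proof}
Consider the integers $m_i=\delta^{-\lambda}\varphi_i[\lambda]$. Let $h=\max_{i<j}K^A(m_i+m_j\mid V)$ and $\Sigma=\{m\in\Z:K^A(m\mid V)\le h\}$. Call $(q_1,\dots,q_k)\in\Z^k$ a row if $q_i+q_j\in\Sigma$ for all $i<j$. There are finitely many rows because $k\ge3$. Enumerate them, and keep a row if it differs in every column from every row kept earlier. Let $N$ be the number kept.

The row $(m_1,\dots,m_k)$ agrees with a kept row in some column $i$, which we may take to be independent of $n$. Thus $K^A(m_i\mid V)\le\log N+O(\log r_n)$. Now replace each entry $q_j$ of each kept row with $kq_j+j$. The resulting matrix has distinct entries and at most $2k|\Sigma|$ sums. Hence $cN^{\kappa'}\le2k\cdot2^{h+1}$, and the lemma follows.
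\end{proof}

\section{Effective dimension of pinned distances}\label{sec:eff}

In this section we fix an oracle $A$, numbers $a,b>0$, and points $x\in B((0,0),\frac1{100})$ and $y\in B((1,0),\frac1{100})$. Put $\rho=|x-y|$ and $\varphi=\arg(y-x)$. We assume the following.
\begin{itemize}
\item[(C1)] $\dim^A(x)\ge a$ and $\dim^A(y)\ge b$.
\item[(C2)] $\dim^{A,x}(\varphi)>0$.
\item[(C3)] $K_r^{A,x}(y)\ge K_r^A(y)-O(\log r)$.
\end{itemize}
Let $\theta=\min\{b,\frac{a+b}2,1\}$ and $u=\dim^{A,x}(\rho)$. We aim to prove $u\ge\Psi(a,b)$, so we may assume throughout that
\[
u<\theta.
\]

Choose $r_n$ so that $K^{A,x}_{r_n}(\rho)/r_n\to u$. From now on $x$ and $y$ stand for the objects $x[1]$ and $y[1]$, and $\rho$ and $\varphi$ are computed from these. Knowing $x$ as an oracle is at least as useful as knowing $x[1]$. Therefore $H(\rho[t]\mid x)\ge ut$ for $t\in[0,1]$, and (C3) gives
\[
I(x;y)=0.
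\]
Compare the identity $H(y\mid x)=H(\rho[1]\mid x)+H(y\mid x,\rho[1])$ with its version in which the pin is an oracle. The left side is unchanged by (C3), and neither term on the right increases. Both terms are thus unchanged, so $H(\rho[1]\mid x)=u$. It follows that
\begin{equation}\label{eq:budget}
H(\rho[1]\mid x,\rho[t])\le u(1-t)\qquad(0\le t\le1).
\end{equation}

We study three nondecreasing Lipschitz functions on $[0,1]$:
\[
f(t)=H(x[t]),\qquad\Theta(t)=H(\varphi[t]\mid x),\qquad D(t)=H(y[t]\mid x,\rho[1]).
\]
The function $D$ records the information in $y$ that the distance misses. By (C1),
\begin{equation}\label{eq:lower}
f(t)\ge at,\qquad D(1)\ge b-u>0.
\end{equation}
The inequality $f(1)+D(1)\le u$ would give $u\ge\frac{a+b}2$, and we will prove a version of it with an explicit error.

We begin with the directions. The first assertion below is a pointwise form of the radial projection bound in \cite{CSrad}.

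\begin{lem}\label{lem:dir}
For $0\le s'\le s\le1$ we have $\Theta(s)\ge\theta s$ and
\begin{equation}\label{eq:ThetaD}
\Theta(s)\ge us'+D(s)-D(s').
\end{equation}
\end{lem}

\begin{proof}
Let $e_1$ and $e_2$ be the infima over $s\in(0,1]$ of $H(\varphi[s]\mid x)/s$ and $H(\varphi[s]\mid y)/s$. By (C2), $e_1>0$. Let $\ell$ be the line through $x$ and $y$. Since $I(x;y)=0$,
\[
I(x[s];\ell[s])\le I(x;\ell[s]\mid y)\le H(\varphi[s]\mid y).
\]
Proposition \ref{prop:inc}(a) now gives $e_2\ge\min\{a,\frac{a+e_1}2,1\}>0$. In the same way, $e_1\ge\min\{b,\frac{b+e_2}2,1\}$. Together these imply $\min\{e_1,e_2\}\ge\min\{a,b,1\}$. Substituting this into the second inequality gives $e_1\ge\theta$.

Given $x$ and $\rho[1]$, the objects $\varphi[t]$ and $y[t]$ determine each other. Hence $\Theta(s)-\Theta(s')\ge D(s)-D(s')$, and \eqref{eq:ThetaD} follows.
\end{proof}

We will often move the pin slightly. If $w>0$, $s\ge0$ and $|x-x'|=O(\delta^w)$, then
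\begin{equation}\label{eq:move}
|x-y|-|x'-y|=|x-y[s]|-|x'-y[s]|+O(\delta^{w+s}).
\end{equation}
This is trivial for $s=0$. For $s>0$ it holds because the left side is $O(\delta^w)$-Lipschitz in $y$ away from $x$. When $w+s\le1$, define
\[
W_{w,s}=\big(x[w],\ y[s],\ |x[w]-y|\,[w+s]\big).
\]
By \eqref{eq:move}, $(x,W_{w,s})$ is equivalent to $(x,y[s],\rho[w+s])$. Also, $W_{w,s}$ contains $x[w]$ and is determined by $(x[w],y)$. Therefore
\begin{equation}\label{eq:W}
H(x\mid W_{w,s})=H(x\mid x[w]),\qquad I(x;y\mid W_{w,s})=0.
\end{equation}

Call $t\in(0,1)$ a \emph{growth point} of a nondecreasing function $h$ if $h(t')>h(t)$ for all $t'>t$.

\subsection{Distance lemmas}

The first lemma treats the case in which $f$ and $D$ grow at complementary scales.

\begin{lem}\label{lem:overlap}
Let $w\in(0,1)$ and $s=1-w$. If $f'(w)$ and $D'(s)$ exist and are positive, then $f'(w)+D'(s)\le u$.
\end{lem}

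\begin{proof}
Take $0<\alpha<f'(w)$ and $0<\tau<D'(s)$. For a small $c>0$, let $w_0$ minimize $f(t)-\alpha t$ on $[w-c,w]$, and put $L=w-w_0$. Then $0<L\le\min\{w_0,s\}$, and for $0\le\lambda\le L$,
\[
f(w_0+\lambda)-f(w_0)\ge\alpha\lambda,\qquad D(s+\lambda)-D(s)\ge\tau\lambda.
\]
Write $W=W_{w_0,s}=(x_0,y_0,\rho_0)$, and note that $w_0+s=1-L$. Let $\mathbf n$ be a unit normal to $y_0-x_0$. Define
\begin{align*}
\xi&=\delta^{-w_0}\frac{(x-x_0)\cdot\mathbf n}{|x_0-y_0|},&
\xi'&=\delta^{L-1}\big(\rho[1]-|x-y_0|+|x_0-y_0|-\rho_0\big),\\
p_1&=\delta^{-s}(y-y_0)\cdot\mathbf n,&
p_2&=\delta^{L-1}\big(|x_0-y|-\rho_0\big).
\end{align*}
The mixed second derivative of the distance function at $(x_0,y_0)$ is $-\mathbf n\mathbf n^T/|x_0-y_0|$. Hence
\[
|x-y|-|x_0-y|-|x-y_0|+|x_0-y_0|=-\delta^{1-L}\xi p_1+O\big(\delta^{1-L}(\delta^{w_0}+\delta^s)\big).
\]
Thus $p_2=\xi p_1+\xi'+O(\delta^L)$. In other words, the point $p=(p_1,p_2)$ lies within $O(\delta^L)$ of the line $\ell=(\xi,\xi')$, and both are bounded. We check the hypotheses of Proposition \ref{prop:inc}(b), given $W$.

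The triple $(x,\rho[1],y_0)$ determines $W$ and $\ell[L]$. Together with $p_1[\lambda]$, it determines $y[s+\lambda]$. So
\[
H(p[\lambda]\mid\ell[L],W)\ge D(s+\lambda)-D(s)\ge\tau\lambda.
\]

Next let $q=\delta^{-w_0}(x-x_0)$, and let $\ell'$ be the line through $q$ parallel to $y_0-x_0$. Its angle is $\varphi+O(\delta^L)$. By Lemma \ref{lem:dir} and Proposition \ref{prop:inc}(a),
\[
I(q[\lambda];\ell'[\lambda]\mid x_0)\ge\min\{\alpha,\theta\}\lambda\qquad(\lambda\le L).
\]
Since $(x_0,y,\xi[\lambda])$ determines $\ell'[\lambda]$ and $I(x;y\mid x_0)=0$, the left side is at most $H(\xi[\lambda]\mid x_0,y)$. As $(x_0,y)$ determines $p[L]$ and $W$, we get
\[
H(\ell[\lambda]\mid p[L],W)\ge\min\{\alpha,\theta\}\lambda.
\]

Proposition \ref{prop:inc}(b), \eqref{eq:W} and \eqref{eq:budget} now yield
\[
\min\{\min\{\alpha,\theta\}+\tau,1\}L\le I(y;x,\rho[1]\mid W)=H(\rho[1]\mid x,W)\le uL.
\]
Because $u<\theta\le1$, this implies $\alpha+\tau\le u$.
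\end{proof}

The second lemma shows that one growth point of $f$ is enough to bound a whole increment of $D$.

\begin{lem}\label{lem:twopins}
If $w$ is a growth point of $f$ and $0\le s'\le s\le1-w$, then
\[
D(s)-D(s')\le H(\rho[w+s]\mid x,y[s'],\rho[w+s']).
\]
\end{lem}

\begin{proof}
Let $x'$ be a copy of $x$ over $(x[w],y)$, independent of $x$, with $x'[w]=x[w]$. Put $\rho'=|x'-y|$. We have
\[
H(x,x'\mid y)=f(w)+2H(x\mid x[w])\ge H(x,x'),
\]
so $I(x,x';y)=0$.

If $|x-x'|\le\delta^{w'}$ for some $w'\in(w,1]$, then $x'$ determines $x[w']$. Independence then gives $f(w')=f(w)$, which is false. So $d:=|x-x'|=\delta^{w+o(1)}$.

Use orthonormal coordinates in which $x=(0,0)$, $x'=(d,0)$ and $y=(p,q)$. If $|q|\le\delta^\eta$ for some $\eta\in(0,1]$, then $(x,x')$ determines $\varphi[\eta]$. This contradicts $H(\varphi[\eta]\mid x,x')=\Theta(\eta)>0$. So $|q|=\delta^{o(1)}$. The formulas
\[
p=\frac{\rho^2-\rho'^2+d^2}{2d},\qquad q^2=\rho^2-p^2
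\]
now show that $(x,x',\rho[w+s],\rho'[w+s])$ determines $y[s]$. Therefore
\begin{align*}
D(s)-D(s')&\le H(y[s]\mid x,y[s'],\rho[w+s])\\
&=H(y[s]\mid x,x',y[s'],\rho[w+s])\\
&\le H(\rho'[w+s]\mid x,x',y[s'],\rho[w+s])\\
&\le H(\rho'[w+s]\mid x',y[s'],\rho'[w+s']).
\end{align*}
The second line uses $I(x';y\mid x)=0$, and the last uses \eqref{eq:move}. Since $x'$ is a copy of $x$, the last quantity equals the one in the statement.
\end{proof}

The third lemma uses a growth point of $D$ to produce a bisector through the pin.

\begin{lem}\label{lem:bisector}
Let $s$ be a growth point of $D$, let $z=1-s$, and let $\ve>0$. There are objects $y_1,y_2$, which are points of the plane, whose perpendicular bisector $\ell$ has the following properties.
\begin{enumerate}
\item[(i)] The line $\ell$ passes within $\delta^{z-o(1)}$ of $x$, and its angle is $\omega=\varphi+o(1)$.
\item[(ii)] For $0\le\lambda\le z$,
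\[
H(\omega[\lambda]\mid x)\ge
\begin{cases}
\theta\lambda&\text{if }\lambda\le s,\\
(1-\kappa)\Theta(s)+\kappa\theta\lambda-\ve&\text{if }\lambda\ge s.
\end{cases}
\]
\item[(iii)] For $0<w\le z$,
\[
I(x[z];y_1,y_2\mid x[w])\le H(\rho[1]\mid x,y[s],\rho[w+s]).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $V=(x,y[s],\rho[1])$. Take a large finite number of copies $y_1,y_2,\dots$ of $y$ over $V$, each independent of the earlier ones, with $y_i[s]=y[s]$ and $|x-y_i|[1]=\rho[1]$. Put $\varphi_i=\arg(y_i-x)$. We show that every pair satisfies (i) and (iii), and that some pair satisfies (ii).

(i) If $|y_1-y_2|\le\delta^{t}$ for some $t\in(s,1]$, then $y_2$ determines $y_1[t]$. Independence gives $D(t)-D(s)=H(y_1[t]\mid V)=0$, which is false. Thus $|y_1-y_2|=\delta^{s+o(1)}$. The distance from $x$ to $\ell$ is
\[
\frac{\big||x-y_1|^2-|x-y_2|^2\big|}{2|y_1-y_2|}\le\delta^{z-o(1)}.
\]
Moving $y_2$ radially by $O(\delta)$ puts it on the circle about $x$ through $y_1$. This rotates the chord by at most $\delta^{z-o(1)}$, so
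\begin{equation}\label{eq:omega}
\omega=\tfrac12(\varphi_1+\varphi_2)+O(\delta^{z-o(1)}),\qquad\varphi_i=\varphi+O(\delta^s).
\end{equation}

(iii) Let $W=W_{w,s}$ and $h=H(\rho[1]\mid x,W)$, so that $h$ is the right side of (iii). By \eqref{eq:move}, the object $W$ is equivalent to the one formed with $y_i$ in place of $y$. In particular, $(x[w],y_i)$ determines $W$. As $I(x;y_i)=0$, we get $I(x;y_i\mid W)=0$. Since $(x,W,\rho[1])$ is equivalent to $V$,
\[
H(y_i\mid W)=h+H(y\mid V),\qquad H(y_1,y_2\mid x,W)=h+2H(y\mid V).
\]
Subadditivity now gives $I(x;y_1,y_2\mid W)\le h$. By \eqref{eq:W}, the left side equals $I(x;y_1,y_2\mid x[w])$, and (iii) follows.

(ii) For $\lambda\le\min\{s,z\}$, use \eqref{eq:omega} and Lemma \ref{lem:dir}. For $s\le\lambda\le z$, \eqref{eq:omega} gives
\[
H(\omega[\lambda]\mid x)=\Theta(s)+H\big((\varphi_1+\varphi_2)[\lambda]\mid x,\varphi[s]\big).
\]
Moreover, $H(\varphi_i[\lambda]\mid x,\varphi[s])=\Theta(\lambda)-\Theta(s)$ for every $i$. Fix $\kappa'<\kappa$ and a finite grid in $[s,z]$. Say that a pair $i<j$ fails at $\lambda$ if
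\[
H\big((\varphi_i+\varphi_j)[\lambda]\mid x,\varphi[s]\big)<\kappa'(\Theta(\lambda)-\Theta(s)).
\]
Suppose that every pair fails at some grid point. If we took enough copies, Ramsey's theorem gives $k$ of them all of whose pairs fail at the same point. This contradicts Lemma \ref{lem:sums}.

So some pair, which we relabel $y_1,y_2$, fails at no grid point. All the functions involved are $1$-Lipschitz in $\lambda$. If the grid is fine enough and $\kappa'$ is close enough to $\kappa$, then
\[
H(\omega[\lambda]\mid x)\ge(1-\kappa)\Theta(s)+\kappa\Theta(\lambda)-\ve
\]
on $[s,z]$. Lemma \ref{lem:dir} completes the proof.
\end{proof}

\subsection{The estimate on one interval}

For $0\le w\le v\le z\le1$, define $\Lambda(w,v,z)$ by
\begin{align*}
(3-2\kappa)\Lambda(w,v,z)={}&f(z)-f(v)-\kappa\theta(1-v)\\
&+(1-2\kappa)\big(f(z)-f(w)-u(1-w)\big).
\end{align*}

\begin{prop}\label{prop:interval}
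Let $w$ be a growth point of $f$ and let $s$ be a growth point of $D$, with $w\le z:=1-s$. Let $0\le s'\le s$, and put
\[
E=f(z)-f(w)+D(s)-D(s')-u(1-w-s').
\]
Then $E\le\max\{0,\ \max_{w\le v\le z}\Lambda(w,v,z)\}$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:bisector} with $0<\ve<(1-\kappa)\Theta(s)$. Write $f=j+m$, where
\[
j(t)=I(x[t];y_1,y_2),\qquad m(t)=H(x[t]\mid y_1,y_2).
\]
Both functions are nondecreasing and $2$-Lipschitz. By Lemma \ref{lem:bisector}(iii) and \eqref{eq:budget},
\begin{equation}\label{eq:j}
j(z)-j(t)\le u(z-t)\qquad(0<t\le z).
\end{equation}
Using Lemma \ref{lem:twopins} as well, we get
\begin{align*}
u(1-w-s')&\ge H(\rho[1]\mid x,y[s'],\rho[w+s'])\\
&\ge H(\rho[w+s]\mid x,y[s'],\rho[w+s'])+H(\rho[1]\mid x,y[s],\rho[w+s])\\
&\ge D(s)-D(s')+j(z)-j(w).
\end{align*}
That is,
\begin{equation}\label{eq:Em}
E\le m(z)-m(w).
\end{equation}
We may therefore assume that $m(z)>m(w)$. Let $v\in[w,z)$ be the largest point with $m(v)=m(w)$, and put
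\[
\sigma=\min\left\{\theta,\ \kappa\theta+\frac{(1-\kappa)\Theta(s)-\ve}{z-v}\right\}.
\]
By Lemma \ref{lem:bisector}(ii), $H(\omega[\lambda]\mid x)\ge\sigma\lambda$ for $0\le\lambda\le z-v$.

Suppose that $v\le t<t'\le z$ and $\tau>0$, and that $m(t+\lambda)-m(t)\ge\tau\lambda$ for $0\le\lambda\le t'-t$. Rescale the square with corner $x[t]$ to unit size. Apply Proposition \ref{prop:inc}(b), given $x[t]$, to the images of $x$ and of the bisector, with $L=t'-t$. The rescaled bisector is computed from $(x[t],y_1,y_2)$, so the hypotheses hold and
\begin{equation}\label{eq:step}
j(t')-j(t)\ge\min\{\sigma+\tau,1\}(t'-t).
\end{equation}

For $\eta>0$ and $i\ge1$, let $t_i$ be the largest minimizer of $m(t)-i\eta t$ on $[v,z]$. The sequence $t_i$ is nondecreasing and eventually equals $z$. Since $m(t_1)-m(v)\le\eta$, we have $t_1\to v$ as $\eta\to0$. By minimality,
\begin{align*}
m(t)-m(t_i)&\ge i\eta(t-t_i)\qquad(t_i\le t\le z),\\
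m(t_{i+1})-m(t_i)&\le(i+1)\eta(t_{i+1}-t_i).
\end{align*}
Whenever $t_i<z$, compare \eqref{eq:step} on $[t_i,z]$ with \eqref{eq:j}. As $u<1$, this gives $\sigma+i\eta\le u$. In particular $\sigma<\theta$, so $\sigma$ equals the second term in its definition. Now \eqref{eq:step} on $[t_i,t_{i+1}]$ gives
\[
j(t_{i+1})-j(t_i)\ge m(t_{i+1})-m(t_i)+(\sigma-\eta)(t_{i+1}-t_i).
\]
Summing over $i$ and letting $\eta\to0$, we obtain
\[
j(z)-j(v)\ge m(z)-m(v)+\sigma(z-v).
\]

Combine this with \eqref{eq:Em}, $f=j+m$ and $\Theta(s)\ge\theta s$. The result is
\begin{align*}
2E&\le f(z)-f(v)-\sigma(z-v)\\
&\le f(z)-f(v)-\kappa\theta(1-v)-(1-2\kappa)\Theta(s)+\ve.
\end{align*}
Finally, \eqref{eq:ThetaD} says that $\Theta(s)\ge E-f(z)+f(w)+u(1-w)$. Substituting, we find $(3-2\kappa)E\le(3-2\kappa)\Lambda(w,v,z)+\ve$. Take the maximum over $v$ and let $\ve\to0$.
\end{proof}

\subsection{Summing over the intervals}

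Define
\[
\beta(z)=D(1)-D(1-z),\qquad G(z)=\max\Big\{0,\ \max_{0\le w\le v\le z}\Lambda(w,v,z)\Big\}.
\]
Both functions are nondecreasing and Lipschitz, and they vanish at $0$. We claim that
\begin{equation}\label{eq:super}
\Lambda(w,v,z)\le G(z)-G(w).
\end{equation}
This is clear if $G(w)=0$. Otherwise $G(w)=\Lambda(w_0,v_0,w)$ for some $w_0\le v_0\le w$, and
\[
G(z)\ge\Lambda(w_0,v_0,z)=G(w)+\frac{2-2\kappa}{3-2\kappa}\big(f(z)-f(w)\big)\ge G(w)+\Lambda(w,v,z).
\]

For a continuous nondecreasing $h$ on $[0,1]$, let $\spt h$ be the closed set of points near which $h$ is not constant. The growth points of $h$ are dense in $\spt h$. Indeed, if $h(t)<h(t')$, then the last point at which $h$ equals $\frac12(h(t)+h(t'))$ is a growth point in $(t,t')$.

It follows that, for $w\in\spt f$, $z\in\spt\beta$ and $w\le z\le z'\le1$,
\begin{equation}\label{eq:window}
f(z)-f(w)+\beta(z')-\beta(z)\le u(z'-w)+G(z)-G(w).
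\end{equation}
For $w<z$, approximate $w$ and $1-z$ by growth points of $f$ and $D$, and use Proposition \ref{prop:interval} and \eqref{eq:super}. For $w=z$, approximate $w$ by growth points of $f$, and use Lemma \ref{lem:twopins} with $s=1-w$ together with \eqref{eq:budget}.

By \eqref{eq:lower}, $0\in\spt f$ and $\spt\beta\ne\emptyset$. Let $z_*=\max\spt\beta$, so that $\beta(z_*)=D(1)$.

\begin{lem}\label{lem:sum}
$f(z_*)+D(1)\le uz_*+G(z_*)$.
\end{lem}

\begin{proof}
Suppose not. Then for some $\ve>0$ the function
\[
\Phi(t)=f(t)+\beta(t)-G(t)-(u+\ve)t
\]
satisfies $\Phi(z_*)>0=\Phi(0)$. Lipschitz functions are differentiable almost everywhere and map null sets to null sets. So there is $c\in(0,\Phi(z_*))$ such that $f$, $\beta$ and $G$ are differentiable at every point of $\Phi^{-1}(c)$.

Let $S=(\spt f\cap[0,z_*])\cup\{z_*\}$, and let $p$ be the largest point of $S$ with $\Phi(p)\le c$. Then $p<z_*$ and $p\in\spt f$. Put
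\[
z=\inf\big(\spt\beta\cap(p,z_*]\big),\qquad z'=\inf\big(S\cap(p,z_*]\cap[z,z_*]\big).
\]
The function $\beta$ is constant on $[p,z]$, and $f$ is constant on $[z,z']$. Hence \eqref{eq:window} with $w=p$ gives $\Phi(z')\le\Phi(p)\le c$. Since $z'\in S$, the maximality of $p$ forces $z'=z=p$.

Thus both $S$ and $\spt\beta$ accumulate at $p$ from the right. As $\Phi>c$ on $S\cap(p,z_*]$, we conclude that $\Phi(p)=c$, that $p\in(0,1)$, and that $\Phi'(p)\ge0$.

We now bound the derivatives at $p$. Taking $w=p$ and $z'=z\downarrow p$ in \eqref{eq:window} gives $f'(p)-G'(p)\le u$. Taking $w=z=p$ and $z'\downarrow p$ gives $\beta'(p)\le u$. If $f'(p)$ and $\beta'(p)$ are both positive, then their sum is at most $u$ by Lemma \ref{lem:overlap}. Since $G'(p)\ge0$, in every case $\Phi'(p)\le-\ve$. This is a contradiction.
\end{proof}

\subsection{Main effective theorem}

\begin{thm}\label{thm:eff}
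Suppose that $x\in B((0,0),\frac1{100})$, $y\in B((1,0),\frac1{100})$, the oracle $A$ and the numbers $a,b>0$ satisfy \textup{(C1)--(C3)}. Then
\[
\dim^{A,x}(|x-y|)\ge\Psi(a,b).
\]
\end{thm}

\begin{proof}
As above, we may assume $u<\theta$. Then $b-u>0$ and $a+b-2u>0$.

If $G(z_*)=0$, then Lemma \ref{lem:sum} and \eqref{eq:lower} give $(a-u)z_*+b-u\le0$. This is impossible, since the left side is affine in $z_*$ and positive at both $0$ and $1$. So $G(z_*)=\Lambda(w,v,z_*)$ for some $w\le v\le z_*$. With $z=z_*$, Lemma \ref{lem:sum} rearranges to
\[
f(z)+f(v)+\kappa\theta(1-v)+(1-2\kappa)\big(f(w)+u(1-w)\big)+(3-2\kappa)\big(D(1)-uz\big)\le0.
\]
By \eqref{eq:lower}, the affine function
\begin{align*}
Q(w,v,z)={}&az+av+\kappa\theta(1-v)+(1-2\kappa)\big(aw+u(1-w)\big)\\
&+(3-2\kappa)(b-u-uz)
\end{align*}
is nonpositive somewhere on the simplex $0\le w\le v\le z\le1$. It is therefore nonpositive at a vertex. At three of the vertices,
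\begin{align*}
Q(0,0,0)&=\kappa\theta+(1-2\kappa)u+(3-2\kappa)(b-u)>0,\\
Q(0,1,1)&=2(a+b-2u)+(1-2\kappa)(b-u)>0,\\
Q(1,1,1)&=(3-2\kappa)(a+b-2u)>0.
\end{align*}
Hence $Q(0,0,1)=a+(3-2\kappa)b+\kappa\theta-(5-2\kappa)u\le0$, as required.
\end{proof}

\section{Reduction to the classical bounds}

A finite measure $\mu$ is $t$-Frostman if $\mu(B(z,r))=O(r^t)$ uniformly in $z$. To find points satisfying (C2), we use a weak form of the thin tubes theorem of Orponen, Shmerkin and Wang \cite[Corollary 2.21]{OSW}; see also \cite[Section 5]{FS}.

\begin{thm}\label{thm:OSW}
Let $\mu$ and $\nu$ be probability measures on $\R^2$ with disjoint compact supports, both Frostman with a positive exponent. Suppose that no line has full measure for both. Then there are $\sigma,C>0$ and a Borel set $Z$ with $(\mu\times\nu)(Z)>0$ such that
\[
\nu(T\cap Z_x)\le Cr^\sigma
\]
for every $x\in\spt\mu$, every $r>0$ and every tube $T$ of width $r$ containing $x$. Here $Z_x=\{y:(x,y)\in Z\}$.
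\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $0<a'<a$ and $0<b'<b$. By Frostman's lemma, there are an $a'$-Frostman probability measure $\mu$ and a $b'$-Frostman probability measure $\nu$, compactly supported in $X$ and $Y$ respectively. Restrict them to small balls about distinct points of their supports, normalize, and apply a similarity. We may then assume that
\[
\spt\mu\subseteq B((0,0),\tfrac1{100}),\qquad\spt\nu\subseteq B((1,0),\tfrac1{100}).
\]
Since $\Psi$ is continuous, it suffices to find $x\in\spt\mu$ with $\dim_H(\Delta_x(\spt\nu))\ge\Psi(a',b')$.

If both supports lie on one line, then $y\mapsto|x-y|$ is an isometry on $\spt\nu$ for each $x\in\spt\mu$, and we are done. Otherwise take $\sigma$ and $Z$ from Theorem \ref{thm:OSW}. Let $A$ compute the oracle of Theorem \ref{thm:p2s}(ii) for $\spt\nu$, as well as the $\nu$-measures of all dyadic squares.

By Theorem \ref{thm:p2s}(i), almost every point for a $t$-Frostman measure has effective dimension at least $t$ relative to any fixed oracle. So we can choose $x\in\spt\mu$ with $\dim^A(x)\ge a'$ and $\nu(Z_x)>0$. The image of $\nu|_{Z_x}$ under $y\mapsto\arg(y-x)$ is $\sigma$-Frostman. Hence $\nu$-almost every $y\in Z_x$ satisfies $\dim^A(y)\ge b'$ and (C2).

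For (C3), let $Q_r(y)$ be the dyadic square of side $2^{-r}$ containing $y$. Coding with respect to $\nu$ gives
\[
K_r^A(y)\le-\log\nu(Q_r(y))+O(\log r).
\]
By Kraft's inequality, the squares $Q$ of side $2^{-r}$ with $\nu(Q)<r^{-2}2^{-K^{A,x}(Q)}$ have total measure at most $r^{-2}$. The Borel--Cantelli lemma shows that, for $\nu$-almost every $y$ and all large $r$,
\[
K_r^{A,x}(y)\ge-\log\nu(Q_r(y))-2\log r.
\]
Thus some $y\in\spt\nu$ satisfies (C1)--(C3) with parameters $a'$ and $b'$. Theorems \ref{thm:eff} and \ref{thm:p2s}(ii) finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exc}]
Let $M(u,b)$ denote the maximum in the statement. If $a>M(u,b)$, then $\theta\ge u$ and $a+(3-2\kappa)b+\kappa\theta\ge(5-2\kappa)u$. So $\Psi(a,b)\ge u$.

Choose compact sets $Y_k\subseteq Y$ of positive dimensions $b_k\to b$, and put $u_k=\min\{u,b_k\}$. The set
\[
X_k=\{x:\dim_H(\Delta_x(Y_k))<u_k-1/k\}
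\]
is Borel, because each Hausdorff content of $\Delta_x(Y_k)$ is upper semicontinuous in $x$. Theorem \ref{thm:main} and the previous paragraph give $\dim_H(X_k)\le M(u_k,b_k)$. For every $k_0$ we have $\E_u(Y)\subseteq\bigcup_{k\ge k_0}X_k$. Letting $k_0\to\infty$ proves the bound.

The last assertion holds because $(5-3\kappa)u-(3-2\kappa)b\le2u-b$ exactly when $u\le2b/3$.
\end{proof}

Sharpness comes from the lattice examples for projections that go back to Kaufman and Mattila \cite{KM}. We transfer them to distances by the change of variables behind Elekes's circle grids \cite{Ele}.

\begin{prop}\label{prop:sharp}
Let $0<b<2$ and $b/2<u\le\min\{b,1\}$. For every $0<a<2u-b$ there is a compact $Y\subseteq\R^2$ with $\dim_H(Y)=b$ and $\dim_H(\E_u(Y))\ge a$.
\end{prop}

\begin{proof}
Let $\delta_n$ decrease to zero sufficiently rapidly, and put $q_n=\lceil\delta_n^{-b/2}\rceil$ and $h_n=\lceil\delta_n^{-a/2}\rceil$. Let $C$ be the set of $t\in[0,1]$ that lie within $\delta_n$ of $q_n^{-1}\Z$ for every $n$. Let $\Gamma$ be the set of $\gamma\in[0,1]$ that, for every $n$, lie within $\delta_n$ of a fraction with denominator at most $h_n$. These fractions are $h_n^{-2}$-separated, and a fixed interval $J$ contains $\gtrsim|J|h_n^2$ of them when $n$ is large. The standard estimate for Cantor sets \cite[Example 4.6]{Fal} gives $\dim_H(C)\ge b/2$ and $\dim_H(\Gamma)\ge a$.

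The set $P=C\times(C+2)$ has dimension $b$, by the product inequality and the covers at the scales $\delta_n$. So does its diffeomorphic image
\[
Y=\{y=(y_1,y_2):y_2>0,\ (y_1,|y|^2)\in P\}.
\]
For $\gamma\in\Gamma$ and $x=(\gamma/2,0)$ we have $|x-y|^2=|y|^2-\gamma y_1+\gamma^2/4$. For each $n$, these values are covered by $O(q_nh_n)$ intervals of length $O(\delta_n)$. Hence $\dim_H(\Delta_x(Y))\le\frac{a+b}2<u$.
\end{proof}

\section{Universal pin sets}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Let $Y$ be analytic, with $b=\dim_H(Y)$ and $u=\min\{b,1\}$. The distance map is Lipschitz, so $\dim_H(\Delta_x(Y))\le u$ for every $x$. We may assume that $b>0$. Since $b\ge u$, Corollary \ref{cor:exc} gives
\[
\dim_H(\E_u(Y))\le(2-\kappa)u.
\]
If $\dim_H(X)>(2-\kappa)u$, then $X$ contains a point outside $\E_u(Y)$. This is the required pin.
\end{proof}

The proof shows that one pin in $X$ can be chosen to serve any countable family of analytic sets when $\dim_H(X)>2-\kappa$. On the other hand, Proposition \ref{prop:sharp} with $u=b=1$ gives sets that are not universal and have dimension at least any prescribed number below one. The optimal threshold in Theorem \ref{thm:universal} therefore lies in $[1,2-\kappa]$, and Conjecture \ref{conj} predicts that it equals $1$.

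\end{document}
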